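\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cU{{\mathcal U}}
\def\f{{\mathbf f}}

\begin{document}
\title{Orbit equivalence, mixing and free products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a free product of infinite amenable groups, for example a free group of finite or infinite rank. We show that every essentially free, ergodic, probability measure preserving action of $\Gamma$ is orbit equivalent (OE) to an action of $\Gamma$ that is mixing of all orders. A variant of the construction yields a free mixing action of $\F_2\times\Z$ whose crossed product has two Cartan subalgebras that are not unitarily conjugate. This answers a question of Popa.
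\end{abstract}

\noindent{\bf Keywords}: orbit equivalence, mixing, treeable equivalence relations, Cartan subalgebras.\\
{\bf MSC}: 37A20, 37A25

\section{Introduction}

Throughout, $(X,\mu)$ is a non-atomic standard probability space and null sets are ignored. An {\em action} $\alpha$ of a countable group $\Gamma$ consists of measure-preserving transformations $\alpha^g$ of $X$ with $\alpha^{gh}=\alpha^g\alpha^h$. It is {\em free} if almost every point has trivial stabilizer. Two actions are {\em orbit equivalent} (OE) if some measure-space isomorphism carries the orbits of one onto the orbits of the other.

The action $\alpha$ is {\em mixing of all orders} if for every $r\ge2$ and all $f_1,\dots,f_r\in L^\infty(X)$,
$$\int\prod_{j=1}^r f_j\circ\alpha^{g_j}\,d\mu\longrightarrow\prod_{j=1}^r\int f_j\,d\mu$$
as all the elements $g_jg_l^{-1}$, $j\ne l$, tend to infinity. The case $r=2$ is {\em mixing}.

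How much mixing can be found in a given OE class? For an infinite amenable group, every free ergodic action is OE to a Bernoulli shift, by the theorems of H. Dye [Dy59] and of D. Ornstein and B. Weiss [OW80]. For a group with property (T), A. Ioana showed that a free action OE to a free ergodic profinite action is virtually conjugate to it [Io11], and so is not even weakly mixing. A theorem of I. Epstein and T. Tsankov [ET10] implies that, for groups without the Haagerup property, no mixing action is OE to a profinite one.

Free groups lie between these extremes. For $n\ge2$ the group $\F_n$ has a continuum of OE classes [GP05], while its nontrivial Bernoulli shifts form a single class by a theorem of L. Bowen [Bo11]. Spectral gap cannot be found in every class either, because strong ergodicity is an OE invariant.

On the positive side, G. Hjorth proved that every ergodic treeable measure-preserving equivalence relation of cost $n$ is generated by a free action of $\F_n$ [Hj06]. B. Miller and A. Tserunyan made each generator ergodic, and asked whether every nontrivial element can be made ergodic [MT18, Question 1.8]. After partial progress by Dai, this was answered by K. Wr\'obel, who found a totally weak mixing action in every OE class [Wr26]. Whether mixing can always be reached has, to our knowledge, remained open. Our main result gives the following.

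\begin{thm}\label{thm:treeable}
Let $1\le n\le\infty$ and let $\Gamma$ be a free product of $n$ countably infinite amenable groups. Every ergodic treeable measure-preserving equivalence relation of cost $n$ on $(X,\mu)$ is the orbit relation of a free action of $\Gamma$ that is mixing of all orders. In particular, every free ergodic action of $\Gamma$ is OE to such an action.
\end{thm}

So every OE invariant of free ergodic actions of $\F_n$ takes all of its values on mixing actions. Applying the theorem to profinite actions and to the actions built in [PV10] and [GL09] gives three examples.

\begin{cor}
Each of the following can be chosen free and mixing of all orders:
\begin{itemize}
\item an action of $\F_2$ that is OE to a prescribed free ergodic profinite action of $\F_2$;
\item an action of $\F_\infty$ whose orbit relation and crossed product have a prescribed countable subgroup of $\mathbb R_{>0}$ as fundamental group;
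\item an action of $\F_2$ on $[0,1]^G$ whose orbits lie inside the shift orbits, where $G$ is any countable non-amenable group.
\end{itemize}
\end{cor}

There is a related question about von Neumann algebras. S. Popa asked whether the crossed product of a free mixing action of a non-amenable group can fail to have a unique Cartan subalgebra up to unitary conjugacy [Po13]. We know of no earlier example. A simpler form of our construction provides one.

\begin{thm}\label{thm:cartan}
There is a free mixing action of $G=\F_2\times\Z$ whose orbit relation $R$ is isomorphic to $R\times R_0$, where $R_0$ is the ergodic hyperfinite relation of type {\rm II}$_1$. The factor $L^\infty(X)\rtimes G$ has two Cartan subalgebras that are not unitarily conjugate.
\end{thm}

The two subalgebras we exhibit are conjugate by an automorphism. We do not know whether this can be avoided.

\subsection{Statement of results}

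Let $I$ be a nonempty finite or countable set. Let $\Lambda_i$, $i\in I$, be countably infinite amenable groups and let $\Gamma$ be their free product. A {\em syllable} is a nontrivial element of some $\Lambda_i$.

\begin{defn}
An action $\alpha$ of $\Gamma$ is {\em admissible} if it is free and each $\Lambda_i$ acts ergodically. A {\em rewiring} of $\alpha$ is an action $\beta$ such that, for every $i$, the restriction $\beta|\Lambda_i$ is free and has the same orbits as $\alpha|\Lambda_i$.
\end{defn}

If $\alpha$ is admissible and $\beta$ is a rewiring, then $\beta^gx=\alpha^hx$ for a reduced word $h$ with as many syllables as $g$. Hence $\beta$ is also admissible, and it has the same $\Gamma$-orbits as $\alpha$.

\begin{thm}\label{thm:main}
Every admissible action $\alpha$ of $\Gamma$ has a rewiring $\beta$ that is mixing of all orders. Given $\epsilon>0$ and a finite set $K$ of syllables, one can arrange that $\beta^\lambda=\alpha^\lambda$ for all $\lambda\in K$ outside a set of measure at most $\epsilon$.
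\end{thm}

\begin{proof}[Proof of theorem \ref{thm:treeable}]
Miller and Tserunyan [MT18] prove that an ergodic treeable relation of cost $n\in\{1,2,\dots,\infty\}$ is generated by a free action of $\F_n$ in which each generator is ergodic. By [Dy59] and [OW80], the orbits of the $i$-th generator are the orbits of a free action of $\Lambda_i$. Together these form an admissible action of $\Gamma$ that generates the relation, and theorem \ref{thm:main} applies. For the last assertion, the orbit relation of any free action of $\Gamma$ is treeable of cost $n$ [Ga00].
\end{proof}

\subsection{The idea behind the construction}

Here is an informal sketch for $\Gamma=\F_2=\langle A,C\rangle$. Draw an orbit as a 4-regular tree and cut each edge with a small probability $p$. Suppose that behind every cut we could attach a piece of an unrelated orbit. The correlation between a point and its $g$-translate would then be multiplied by $(1-p)^{|g|}$. Repeating this with smaller and smaller $p$ would produce a mixing action, but the orbits would be lost.

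Instead we shuffle. The cuts divide each $A$-line into segments. We permute these at random inside long blocks, and each vertex drags its $C$-edges along. We do the same to the $C$-lines. The orbits do not change, and by the ergodic theorem the piece now found behind a cut looks unrelated.

The difficulty is the order of the quantifiers. For the orbits to survive in the limit, the next value of $p$ must be tiny in terms of the present block length. The present shuffle must therefore imitate cutting along words that are far longer than its blocks.

This is where the idea of [Bo11] enters. If each coset of a free factor is rewired using only its own independent labels, then the rewirings met along a reduced word are again independent. So the averaging operator of a word is the product of the averaging operators of its syllables. These are contractions, and a bounded number of them already destroys the correlation. The resulting estimate holds for all words at once. Only afterwards do we replace the random labels by functions on $X$, and this can be done accurately on any finite set of words.

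Several other ingredients are borrowed. The function $(1-p)^{|g|}$ is U. Haagerup's [Ha79], and Hjorth used the Haagerup property to approximate arbitrary actions by mixing ones [Hj09]. Bowen rewired generators along their orbits to show that OE classes are weakly dense [Bo15]. Random rearrangement as a source of mixing goes back to Ornstein [Or72]. Randomness is removed by the method of M. Ab\'ert and B. Weiss [AW13], in the relative form of R. Tucker-Drob [TD15].

\subsection{Organization}

In \S\ref{sec:one} we compare cutting with shuffling for one amenable group. The comparison is extended to free products in \S\ref{sec:product}. In \S\ref{sec:derandom} a random shuffle is replaced by a rewiring of the given action. Theorem \ref{thm:main} is proven in \S\ref{sec:limit} and theorem \ref{thm:cartan} in \S\ref{sec:cartan}.

\section{Cutting and shuffling one factor}\label{sec:one}

Let $\Lambda$ be a countably infinite amenable group. It acts on $Y=[0,1]^\Lambda$, with product measure, by $(\lambda y)(h)=y(h\lambda)$. This action is free and weakly mixing. By [OW80] its orbit relation is an increasing union of Borel equivalence relations with finite classes.

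\begin{defn}
Let $E$ be a Borel subrelation of the orbit relation with finite classes, called {\em tiles}, and choose a base point in each tile in a Borel way. The {\em type} of $y$ consists of the set $\{\lambda:(\lambda y,y)\in E\}$ together with the element $\lambda$ for which $\lambda y$ is the base point of the tile of $y$. We call $E$ a {\em tiling} if there are finitely many types and the one-point tiles have positive measure. Let $\varphi(\lambda)$ be the measure of $\{y:(\lambda y,y)\in E\}$.
\end{defn}

The function $\varphi$ is finitely supported and $\sup_{\lambda\ne e}\varphi(\lambda)<1$. There are tilings with $\varphi$ as close to $1$ as we like on a given finite set. To get one, take a large finite subrelation and break a suitable union of classes, of small positive measure, into single points. The {\em trivial} tiling has only one-point tiles.

Distinct points of one tile have distinct types. Pulling $E$ back by $\lambda\mapsto\lambda y$ gives a random partition of $\Lambda$ whose law is invariant under right translation. We call its parts tiles as well.

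Fix a tiling $E$. Choose finite subrelations $E\subset E_1\subset E_2\subset\cdots$ whose union is the orbit relation, by applying hyperfiniteness to the set of base points. Fix $n$ and call the classes of $E_n$ {\em blocks}.

Let $\Omega=Y\times[0,1]^\Lambda$. The second coordinate puts independent uniform labels on the points of each orbit. In each block, list the base points of a given type in two ways: by a fixed Borel linear order on $Y$, and by their second labels. Let $\sigma$ send the first list to the second. Extend it to tiles by $\sigma(\lambda\omega)=\lambda\sigma(\omega)$, for $\omega$ a base point and $\lambda\omega$ in its tile. Then $\sigma$ is a bijection of $\Omega$ that preserves every orbit, so it preserves the measure. Given $y$, it permutes the tiles of each kind in each block uniformly and independently.

Define $b(\lambda,\omega)\in\Lambda$ by
$$\sigma\lambda\sigma^{-1}\omega=b(\lambda,\omega)\,\omega.$$
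We regard $b$ as a random permutation of $\Lambda$ that fixes $e$. If $\lambda\sigma^{-1}\omega$ and $\sigma^{-1}\omega$ share a tile then $b(\lambda,\omega)=\lambda$. Hence
\begin{equation}\label{eq:close}
\Pr\big(b(\lambda)\ne\lambda\big)\le1-\varphi(\lambda).
\end{equation}

Now let $\alpha$ be an ergodic action of $\Lambda$ on $X$. For $x\in X$ we define two random functions $\xi:\Lambda\to X$ with $\xi_e=x$.
\begin{itemize}
\item The {\em shuffled process} is $\xi_\lambda=\alpha^{b(\lambda)}x$.
\item For the {\em cut process}, sample the random partition of $\Lambda$. Put $x_D=x$ for the tile $D$ containing $e$, and choose the other $x_D$ independently with law $\mu$. Set $\xi_\lambda=\alpha^\lambda x_D$ for $\lambda\in D$.
\end{itemize}

Let $\cB$ be the set of measurable functions $X\to[-1,1]$ with the $L^1$ metric. A {\em test} is a family $\f=(f_g)_{g\in S}$ in $\cB$ indexed by a finite nonempty set $S$ of group elements. We call $S$ its {\em support} and $|S|$ its {\em size}. Write $\Phi_n(\f)(x)$ and $\Psi(\f)(x)$ for the expectation of $\prod_{g\in S}f_g(\xi_g)$ under the shuffled and the cut process respectively.

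If $x$ has law $\mu$ then so does each $\xi_g$. Therefore, for two tests with the same support,
\begin{equation}\label{eq:lip}
\|\Phi_n(\f)-\Phi_n(\f')\|_1\le\sum_{g\in S}\|f_g-f'_g\|_1,
\end{equation}
and likewise for $\Psi$.

\begin{prop}\label{prop:one}
Let $r\ge1$ and let $\cF\subset\cB$ be finite. Then $\|\Phi_n(\f)-\Psi(\f)\|_1\to0$ as $n\to\infty$, uniformly over all tests of size at most $r$ with values in $\cF$.
\end{prop}

\begin{proof}
Let $\Lambda$ act diagonally on $X\times Y$ and on $X\times\Omega$. Tiles, types, blocks and $\sigma$ lift to these spaces. Let $\cU$ be the finite set of products of at most $r$ functions of the form $f\circ\alpha^\lambda$ with $f\in\cF$ and $\varphi(\lambda)>0$.

For $v\in X\times Y$, consider the points that have the same type and the same block as $v$. Let $N_n(v)$ be their number, and let $A_nu(v)$ be the average of $u\in\cU$ over them. The $A_n$ are conditional expectations onto a decreasing sequence of $\sigma$-algebras. Since $Y$ is weakly mixing, $X\times Y$ is ergodic, so the intersection of these $\sigma$-algebras is generated by the type. The type is independent of $x$. By reverse martingale convergence, $A_nu\to\int u\,d\mu$ in $L^1$. Also $N_n\to\infty$ almost everywhere, by recurrence. So the function
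$$\delta_n=2\min(1,r/N_n)+\sum_{u\in\cU}\Big|A_nu-\int u\,d\mu\Big|$$
tends to $0$ in $L^1$.

Let $\f$ be a test as in the statement. Let $v=(x,\omega)$ be random and put $p=\sigma^{-1}v$. In the shuffled process, $\xi_\lambda$ is the $X$-coordinate of $\sigma(\lambda p)$. Divide $S$ into parts $S_0,S_1,\dots,S_q$ according to the tile that contains $\lambda p$. Here $S_0$, which may be empty, corresponds to the tile of $p$. For $l\ge1$ pick $\lambda_l\in S_l$ and put
$$u_l=\prod_{\lambda\in S_l}f_\lambda\circ\alpha^{\lambda\lambda_l^{-1}}\in\cU.$$
Because $\sigma$ acts on each tile by a translation,
$$\prod_{\lambda\in S}f_\lambda(\xi_\lambda)=\prod_{\lambda\in S_0}f_\lambda(\alpha^\lambda x)\prod_{l=1}^qu_l\big(\sigma(\lambda_lp)\big).$$

Condition on $x$, on $y$, and on the group element that carries $v$ to $p$. The points $\sigma(\lambda_lp)$ then have the following law. Pick them independently and uniformly among the points with the type and block of $\lambda_lp$, and condition on their lying in distinct tiles, none of which is the tile of $v$. This last event fails with probability at most $\sum_l\min(1,r/N_n(\lambda_lp))$. Without it, the expectation of $\prod_lu_l$ would be $\prod_lA_nu_l(\lambda_lp)$. So the conditional expectation of $\prod_\lambda f_\lambda(\xi_\lambda)$ differs from
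\begin{equation}\label{eq:ideal}
\prod_{\lambda\in S_0}f_\lambda(\alpha^\lambda x)\prod_{l=1}^q\int u_l\,d\mu
\end{equation}
by at most $\sum_{\lambda\in S}\delta_n(\lambda p)$.

The parts $S_0,\dots,S_q$ depend only on $\sigma^{-1}\omega$, which is independent of $x$ and has the same law as $\omega$. So the expectation of (\ref{eq:ideal}) given $x$ is $\Psi(\f)(x)$. Each map $v\mapsto\lambda\sigma^{-1}v$ preserves the measure. We conclude that
$$\|\Phi_n(\f)-\Psi(\f)\|_1\le r\|\delta_n\|_1,$$
and the right side does not depend on $\f$.
\end{proof}

\section{From the factors to the free product}\label{sec:product}

Let $\alpha$ be an admissible action of $\Gamma$. A {\em system of tilings} is a choice of a tiling for every $\Lambda_i$, all but finitely many of them trivial. Fix one, with functions $\varphi_i$. Define $\varphi:\Gamma\to[0,1]$ by multiplying the values of the $\varphi_i$ over the syllables of a reduced word. There is $\theta<1$ with $\varphi\le\theta$ on all syllables, and $\varphi$ is nonzero on only finitely many syllables. Hence $\varphi$ vanishes at infinity.

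Every coset $\Lambda_ih$ has a unique {\em entrance}: the element whose reduced word does not have a syllable of $\Lambda_i$ on the left. The {\em depth} of the coset is the number of syllables of its entrance.

We extend both processes to $\Gamma$ by induction on depth. Put $\xi_e=x$. Once $\xi_h$ is known at the entrance $h$ of $\Lambda_ih$, let $(\xi_{\lambda h})_{\lambda\in\Lambda_i}$ be the $\Lambda_i$-process started at $\xi_h$. Use independent randomness for each coset. The shuffled process then has the form $\xi_g=\alpha^{b(g)}x$, where
\begin{equation}\label{eq:b}
b(\lambda h)=b_{i,h}(\lambda)\,b(h)
\end{equation}
and the $b_{i,h}$ are independent copies of the random permutations of \S\ref{sec:one}.

We keep the notation $\Phi_n,\Psi$ for tests on $\Gamma$, and (\ref{eq:lip}) still holds. The index $n$ now has the following meaning. Fix a dense sequence in $\cB$. For each $i$, take the blocks for $\Lambda_i$ so large that $\|\Phi_n(\f)-\Psi(\f)\|_1<1/n$ for all tests on $\Lambda_i$ of size at most $n$ with values among the first $n$ terms of the sequence. This is possible by proposition \ref{prop:one}. By (\ref{eq:lip}) we then have:

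\medskip
\noindent$(*)$ \ For every $r$ and every totally bounded $\cK\subset\cB$, the convergence $\|\Phi_n(\f)-\Psi(\f)\|_1\to0$ is uniform over the tests of size at most $r$ that have values in $\cK$ and support in a single factor.
\medskip

\begin{prop}\label{prop:uniform}
For every $r$ and every totally bounded $\cK\subset\cB$, the convergence $\|\Phi_n(\f)-\Psi(\f)\|_1\to0$ is uniform over all tests on $\Gamma$ of size at most $r$ with values in $\cK$.
\end{prop}

We first describe $\Psi$ more explicitly. In the cut process every coset is divided into tiles. These generate an equivalence relation on $\Gamma$, whose classes we call {\em clusters}. The cosets are arranged in a tree, so $g$ and $h$ share a cluster exactly when each syllable step on the way from $h$ to $g$ stays within a tile. This has probability $\varphi(gh^{-1})$.

Given the tiles, induction on depth shows that $\xi_g=\alpha^gx_C$ on each cluster $C$. Here $x_{C_e}=x$ for the cluster $C_e$ of the identity, and the other $x_C$ are independent with law $\mu$. Write
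$$m_\alpha(\f)=\int\prod_{g\in S}f_g\circ\alpha^g\,d\mu,$$
with value $1$ for the empty family. Then
\begin{equation}\label{eq:cluster}
\Psi(\f)=\E\Big[\prod_{g\in S\cap C_e}f_g\circ\alpha^g\prod_{C\ne C_e}m_\alpha(\f|_{S\cap C})\Big].
\end{equation}

\begin{lem}\label{lem:compact}
If $\cK$ is totally bounded, then so is the set of all $\Psi(\f)$, where $\f$ has size at most $r$ and values in $\cK$.
\end{lem}

\begin{proof}
By (\ref{eq:cluster}), $\Psi(\f)=\sum_{J\subset S}c_J\prod_{g\in J}f_g\circ\alpha^g$ with $|c_J|\le\Pr(S\cap C_e=J)$. Let $\eta>0$ and let $L$ be the finite set $\{\varphi\ge\eta\}$. The terms with $J\not\subset L$ have total norm at most $r\eta$. There are at most $2^r$ other terms, and they all lie in one totally bounded set that depends only on $\cK$, $L$ and $r$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:uniform}]
Both processes obey the same recursion. For a test $\f$ with support $S$, let $S_i$ be the set of syllables in $\Lambda_i$ that occur as the rightmost syllable of an element of $S$. For $\lambda\in S_i$, let $\f^\lambda$ be the test $g\mapsto f_{g\lambda}$, where $g\lambda$ runs over the elements of $S$ with rightmost syllable $\lambda$. By the independence in the construction,
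\begin{equation}\label{eq:rec}
\Phi_n(\f)=f_e\prod_{i:\,S_i\ne\emptyset}\Phi_n\Big(\big(\Phi_n(\f^\lambda)\big)_{\lambda\in S_i}\Big),
\end{equation}
where $f_e=1$ if $e\notin S$. The same formula holds for $\Psi$. We use induction on $r$, proving the statement for all $\cK$ at once.

Let $r=1$. Write $\Phi_n^gf$ and $\Psi^gf$ for the test with the single value $f$ at $g$. These operators are $L^1$-contractions that fix the constants. For a reduced word $g=\lambda_m\cdots\lambda_1$, (\ref{eq:rec}) gives
$$\Phi_n^g=\Phi_n^{\lambda_1}\cdots\Phi_n^{\lambda_m},\qquad\Psi^g=\Psi^{\lambda_1}\cdots\Psi^{\lambda_m}.$$
Therefore
$$\|\Phi_n^gf-\Psi^gf\|_1\le\sum_{j=1}^m\big\|(\Phi_n^{\lambda_j}-\Psi^{\lambda_j})\Psi^{\lambda_m\cdots\lambda_{j+1}}f\big\|_1.$$
By lemma \ref{lem:compact} and $(*)$, this tends to $0$ uniformly over $f\in\cK$ and over words with at most $m_0$ syllables, for any fixed $m_0$.

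If $g$ has more than $m_0$ syllables, write $g=g'g''$ where $g'$ consists of the leftmost $m_0$ of them. By (\ref{eq:cluster}), both $\Psi^{g'}f$ and $\Psi^gf$ are within $2\theta^{m_0}$ of the constant $\int f\,d\mu$. Hence $\Phi_n^{g'}f$ is within $2\theta^{m_0}+o(1)$ of this constant, and so is $\Phi_n^gf=\Phi_n^{g''}\Phi_n^{g'}f$. Since $m_0$ is arbitrary, the case $r=1$ follows.

Now let $|S|=r\ge2$. Suppose first that the elements of $S$ have no common rightmost syllable, as is the case when $e\in S$. Then every $\f^\lambda$ has size less than $r$. By (\ref{eq:rec}) and (\ref{eq:lip}),
$$\|\Phi_n(\f)-\Psi(\f)\|_1\le\sum_\lambda\|\Phi_n(\f^\lambda)-\Psi(\f^\lambda)\|_1+\sum_i\Big\|(\Phi_n-\Psi)\Big(\big(\Psi(\f^\lambda)\big)_{\lambda\in S_i}\Big)\Big\|_1.$$
Each sum has at most $r$ terms. The first tends to $0$ uniformly by induction. The second does so by lemma \ref{lem:compact} and $(*)$.

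In general, remove the longest string of syllables $w$ with which all the elements of $S$ end on the right. This leaves a test $\f'$ of the kind just treated. By (\ref{eq:rec}), $\Phi_n(\f)=\Phi_n^w\Phi_n(\f')$ and $\Psi(\f)=\Psi^w\Psi(\f')$. So
$$\|\Phi_n(\f)-\Psi(\f)\|_1\le\|\Phi_n(\f')-\Psi(\f')\|_1+\|(\Phi_n^w-\Psi^w)\Psi(\f')\|_1.$$
The last term tends to $0$ uniformly by lemma \ref{lem:compact} and the case $r=1$.
\end{proof}

\section{Removing the randomness}\label{sec:derandom}

Fix an admissible action $\alpha$, a system of tilings, and blocks for each factor. Let $b$ be the random map defined by (\ref{eq:b}).

\begin{prop}\label{prop:derandom}
Let $B\subset\Gamma$ be finite, let $u_1,\dots,u_s:X\times\Gamma^B\to[-1,1]$ be measurable, and let $\eta>0$. Then $\alpha$ has a rewiring $\beta$ whose cocycle $a$, defined by $\beta^gx=\alpha^{a(g,x)}x$, satisfies
$$\Big|\int u_t\big(x,a(\cdot,x)|_B\big)\,d\mu-\E\int u_t(x,b|_B)\,d\mu\Big|<\eta\qquad(1\le t\le s).$$
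\end{prop}

We first realize $b$ as the cocycle of a rewired Bernoulli shift. Let $\hat\Omega=\big(([0,1]^2)^I\big)^\Gamma$ with the action $(h\omega)(g)=\omega(gh)$. By the {\em labels of the coset} $\Lambda_ih$ we mean the $i$-th coordinates of $\omega$ at the points of that coset. Different cosets have independent labels.

Let $\omega_i$ denote the labels of $\Lambda_i$ itself. This is a point of the space $\Omega$ of \S\ref{sec:one} for $\Lambda_i$. The map $\omega\mapsto\omega_i$ is $\Lambda_i$-equivariant, so the shuffle lifts to a measure-preserving transformation $\sigma_i$ of $\hat\Omega$. Define a new action of $\Gamma$ by $\lambda*\omega=\sigma_i\lambda\sigma_i^{-1}\omega$ for $\lambda\in\Lambda_i$, and write $g*\omega=\hat b(g,\omega)\omega$.

The next lemma is the independence argument of [Bo11, \S5]; see also [MRV13].

\begin{lem}\label{lem:bowen}
The random map $\hat b(\cdot,\omega)$ has the same law as $b$.
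\end{lem}

\begin{proof}
Let $b_i$ be the cocycle of \S\ref{sec:one} for $\Lambda_i$. If $h$ is the entrance of $\Lambda_ih$, then
$$\hat b(\lambda h,\omega)=b_i\big(\lambda,(\hat b(h,\omega)\omega)_i\big)\,\hat b(h,\omega)\qquad(\lambda\in\Lambda_i).$$
Each $b_i(\cdot,\omega_i)$ permutes $\Lambda_i\setminus\{e\}$. By induction on $m$, the map $\hat b(\cdot,\omega)$ permutes the reduced words with $m$ syllables and preserves their sequence of factors. On those words it is determined by the labels of the cosets of depth less than $m$.

Condition on these labels. As $\Lambda_ih$ runs over the cosets of depth $m$, the points $(\hat b(h,\omega)\omega)_i$ are read from distinct cosets of depth $m$, starting at entrances that are already determined. So they are independent and have the product law. This is the recursion (\ref{eq:b}).
\end{proof}

\begin{lem}\label{lem:simulate}
Let $A$ and $W\subset\Gamma$ be finite sets. Let finitely many bounded measurable functions $u$ on $X\times A^W$ be given, and let $\eta>0$. There is a measurable $\ell:X\to A$ such that, for each of these functions, $\int u\big(x,(\ell(\alpha^gx))_{g\in W}\big)\,d\mu$ is within $\eta$ of the integral of $u$ for the product of $\mu$ with the uniform measure.
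\end{lem}

\begin{proof}
Take a refining sequence of finite partitions of $X$ that separates points. On the atoms of the $m$-th partition, give $\ell$ independent uniform values. For almost every pair $(x,x')$ the points $\alpha^gx,\alpha^gx'$ with $g\in W$ are all distinct, so they lie in distinct atoms once $m$ is large. By dominated convergence, the mean of each integral tends to the required value and its variance tends to $0$. Now use Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:derandom}]
Enlarging $B$, we may assume that it contains a syllable. Let $I_0$ be the finite set of factors that occur in the words of $B$. Define $c_i^\pm:\hat\Omega\to\Lambda_i$ by $\sigma_i^{\pm1}\omega=c_i^\pm(\omega)\omega$.

For $g\in B$, the map $\omega\mapsto g*\omega$ is a fixed composition of shifts and maps $\sigma_i^{\pm1}$ with $i\in I_0$. So $\hat b|_B$ is computed by a procedure that queries a fixed number of values $c_i^\pm(h\omega)$. Each location $h$ is determined by the earlier answers.

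Let $\delta>0$. Choose a finite $D\subset\Gamma$ that contains all the locations with probability greater than $1-\delta$, and put $\delta'=\delta/(|D||I_0|)$. Choose functions $\tilde c_i^\pm:\hat\Omega\to\Lambda_i$ that depend on finitely many binary digits of the labels and differ from $c_i^\pm$ with probability less than $\delta'$. Let $\tilde b$ be the output of the procedure when it is run on the $\tilde c_i^\pm$. Then:
\begin{itemize}
\item[(i)] with probability greater than $1-3\delta$, this run uses only locations in $D$ and gives $\tilde b=\hat b|_B$;
\item[(ii)] for each $i\in I_0$, with probability greater than $1-2\delta'$ we have $\tilde c_i^-\big(\tilde c_i^+(\omega)\omega\big)\tilde c_i^+(\omega)=e$.
\end{itemize}

The output $\tilde b$, the locations used, and the event in (ii) all depend on finitely many digits. Lemma \ref{lem:simulate} therefore gives a labeling $\ell$ of $X$ such that the equivariant map $\omega(x)=(\ell(\alpha^gx))_{g\in\Gamma}$ has the following properties. The run at $\omega(x)$ stays in $D$ outside a set of measure $3\delta$. The identity in (ii) holds at $\omega(x)$ on a set $X_i$ of measure greater than $1-2\delta'$. Finally, $\int u_t(x,\tilde b(\omega(x)))\,d\mu$ is within $\delta$ of $\E\int u_t(x,\tilde b)\,d\mu$. By (i) and lemma \ref{lem:bowen}, it is then within $7\delta$ of $\E\int u_t(x,b|_B)\,d\mu$.

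Put $s_i^\pm x=\alpha^{\tilde c_i^\pm(\omega(x))}x$. On $X_i$ we have $s_i^-s_i^+x=x$, so $s_i^+$ is injective and measure-preserving there. Since $\alpha|\Lambda_i$ is ergodic, $s_i^+|_{X_i}$ extends to a bijection $\rho_i$ of $X$ that preserves every $\Lambda_i$-orbit. For each sign, $\rho_i^{\pm1}=s_i^\pm$ outside a set of measure $2\delta'$.

Define $\beta^\lambda=\rho_i\alpha^\lambda\rho_i^{-1}$ for $\lambda\in\Lambda_i$ and $i\in I_0$, and let $\beta=\alpha$ on the other factors. This is a rewiring of $\alpha$. We have $a(\cdot,x)|_B=\tilde b(\omega(x))$ unless the run leaves $D$, or $\alpha^hx$ lies in one of the exceptional sets for some $h\in D$. This excludes a set of measure at most $7\delta$. The total error is thus at most $21\delta$, and we take $\delta<\eta/21$.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

In this section we prove theorem \ref{thm:main}. Put $\alpha_0=\alpha$ and $\epsilon_k=2^{-k}\epsilon$. Choose finite sets $\Gamma_k$ increasing to $\Gamma$. Choose increasing finite sets $\cF_k\subset\cB$ of functions of mean zero, whose union is dense among all such functions.

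A {\em $k$-test} is a test of size at most $k$ with values in $\cF_k$. Let $B\subset\Gamma$. A set $S$, or a test with support $S$, is {\em $B$-small} if $SS^{-1}\subset B$. It is {\em $B$-separated} if $gh^{-1}\notin B$ for all distinct $g,h\in S$. These notions, and the numbers $m_\alpha(\f)$, are unchanged when the support is translated on the right.

\begin{prop}\label{prop:induction}
There are rewirings $\alpha_k$ of $\alpha$, increasing finite sets of syllables $K_k\supset K$, and finite sets $B_k\supset\Gamma_k$, such that $K_k$ contains all the syllables in $\Gamma_k$ and the following hold for $k\ge1$.
\begin{enumerate}
\item Outside a set of measure less than $\epsilon_k$, $\alpha_k^\lambda=\alpha_{k-1}^\lambda$ for all $\lambda\in K_k$.
\item Let $\lambda\in\Gamma_k\cap\Lambda_i$ be a syllable. Outside a set of measure less than $\epsilon_k$, we have $\alpha_0^\lambda x=\alpha_k^\kappa x$ for some $\kappa\in K_{k+1}\cap\Lambda_i$.
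\item For every $B_{k+1}$-small $k$-test $\f$, with support $S$,
$$|m_{\alpha_k}(\f)|\le3\epsilon_k+\max\big\{|m_{\alpha_{k-1}}(\f|_J)|:\ \emptyset\ne J\subset S,\ J\text{ is }B_k\text{-small}\big\}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Whenever $K_k$ has been chosen, we choose a $k$-th system of tilings whose function $\varphi^{(k)}$ satisfies
$$\sum_{\lambda\in K_k}\big(1-\varphi^{(k)}(\lambda)\big)<\epsilon_k.$$
We then choose a finite set $B_k\supset\Gamma_k\cup\{e\}$ outside which $\varphi^{(k)}<\epsilon_k/k^2$. These choices depend on $K_k$ but not on any action. Start with any finite set $K_1$ of syllables that contains $K$ and the syllables in $\Gamma_1$.

Suppose that $\alpha_{k-1}$ and $K_k$ are given. Form the cut process of $\alpha_{k-1}$ for the $k$-th system of tilings. For a $k$-test $\f$, (\ref{eq:cluster}) gives
$$\int\Psi(\f)\,d\mu=\E\prod_Cm_{\alpha_{k-1}}(\f|_{S\cap C}).$$
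With probability at least $1-\epsilon_k$, every set $S\cap C$ is $B_k$-small. All the factors have absolute value at most $1$. So $|\int\Psi(\f)\,d\mu|$ is at most $\epsilon_k$ plus the maximum in item 3.

By proposition \ref{prop:uniform}, we can fix blocks such that $\|\Phi_n(\f)-\Psi(\f)\|_1\le\epsilon_k$ for {\em all} $k$-tests. Let $b$ be the corresponding random map. It permutes each $\Lambda_i$, and $\alpha_{k-1}$ has the same $\Lambda_i$-orbits as $\alpha_0$. So there is a finite set of syllables $K_{k+1}\supset K_k$, containing the syllables in $\Gamma_{k+1}$, with the following property. For each syllable $\lambda\in\Gamma_k\cap\Lambda_i$, with probability greater than $1-\epsilon_k$ in $(x,b)$, we have $\alpha_0^\lambda x=\alpha_{k-1}^{b(\kappa)}x$ for some $\kappa\in K_{k+1}\cap\Lambda_i$. Having chosen $K_{k+1}$, we also have $B_{k+1}$.

Only now do we apply proposition \ref{prop:derandom} to $\alpha_{k-1}$, with $B=K_{k+1}\cup B_{k+1}$, to obtain $\alpha_k$. Items 1 and 2 are finitely many strict inequalities for integrals of indicator functions. Their analogues for $b$ hold by (\ref{eq:close}) and by the choice of $K_{k+1}$, so they can be required of $\alpha_k$. In item 3 we may translate $S$ so that $e\in S$, and then $S\subset B_{k+1}$. This leaves finitely many tests. For each of them we require that $m_{\alpha_k}(\f)$ be within $\epsilon_k$ of $\int\Phi_n(\f)\,d\mu$. Item 3 follows.
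\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Recall that the uniform metric $d(T,T')=\mu\{x:Tx\ne T'x\}$ on measure-preserving transformations is complete and bi-invariant. By item 1, $\alpha_k^\lambda$ converges in this metric for every syllable $\lambda$. The limits define an action $\beta$ of $\Gamma$, and $\alpha_k^g\to\beta^g$ for all $g\in\Gamma$. The action $\beta$ is free, its $\Lambda_i$-orbits are contained in those of $\alpha$, and it agrees with $\alpha$ on $K$ outside a set of measure at most $\epsilon$.

Let $\lambda\in\Lambda_i$ be a syllable and let $k$ be large. By item 1, $\beta$ agrees with $\alpha_k$ on $K_{k+1}$ outside a set of measure $\sum_{l>k}\epsilon_l=\epsilon_k$. By item 2, $\alpha^\lambda x$ then lies in the $\beta|\Lambda_i$-orbit of $x$ outside a set of measure $2\epsilon_k$. Letting $k\to\infty$ shows that $\beta$ is a rewiring of $\alpha$.

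It remains to prove mixing. Fix $j$. For $k\ge j$, let $M_k$ be the maximum of $|m_{\alpha_k}(\f)|$ over the $j$-tests that are $B_j$-separated and $B_{k+1}$-small. A nonempty set that is both $B_j$-separated and $B_j$-small is a single point, and the functions in $\cF_j$ have mean zero. So item 3 gives $M_j\le3\epsilon_j$. Subsets of separated sets are separated, so item 3 also gives $M_k\le M_{k-1}+3\epsilon_k$ for $k>j$. Hence $M_k\le6\epsilon_j$ for all $k\ge j$.

Any given test is $B_{k+1}$-small for all large $k$, and $m_{\alpha_k}(\f)\to m_\beta(\f)$. Therefore
$$|m_\beta(\f)|\le6\epsilon_j\quad\text{for every $B_j$-separated $j$-test }\f.$$
As $j$ is arbitrary and $\bigcup_j\cF_j$ is dense, the limit in the definition of mixing of all orders holds for all bounded functions of mean zero. The general case follows by writing each function as a constant plus a function of mean zero and expanding the product.
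\end{proof}

\section{Cartan subalgebras}\label{sec:cartan}

Let $G=\F_2\times\Z$ and let $z$ generate the second factor. To prove theorem \ref{thm:cartan} we again cut orbits into pieces. This time the orbits need not be kept, and every piece is used twice. Exchanging the two copies is an almost central symmetry that correlations barely detect. For stable actions of groups with infinite center, without mixing, see Y. Kida [Ki15].

We use the criterion of V. Jones and K. Schmidt [JS87]. Let $R$ be the orbit relation of an ergodic action $\beta$ of $G$. Then $R\cong R\times R_0$ provided there are orbit-preserving bijections $T_k$ of $X$ and sets $A_k\subset X$ such that, for all $g\in G$ and all measurable $A$,
$$\mu(T_kA\triangle A)\to0,\qquad d(T_k\beta^g,\beta^gT_k)\to0,\qquad\mu(\beta^gA_k\triangle A_k)\to0,$$
while $\mu(T_kA_k\triangle A_k)\not\to0$.

Give the set of actions of $G$ on $X$ the weak topology, in which $\alpha_k\to\alpha$ means $\mu(\alpha_k^gA\triangle\alpha^gA)\to0$ for all $g$ and $A$. This space is Polish.

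\begin{defn}
Let $P$ be a finite partition of $X$, let $K\subset G$ be finite and let $\eta>0$. Let $t:X\to\Z$ be measurable with finite range, let $A\subset X$, and put $Tx=\alpha^{z^{t(x)}}x$. The pair $(t,A)$ is a {\em $(P,K,\eta)$-witness} for $\alpha$ if, outside a set of measure less than $\eta$:
\begin{itemize}
\item $t(Tx)=-t(x)$, and $x$ and $Tx$ lie in the same atom of $P$;
\item exactly one of $x$ and $Tx$ lies in $A$;
\item $t(\alpha^gx)=t(x)$ and $1_A(\alpha^gx)=1_A(x)$ for all $g\in K$.
\end{itemize}
\end{defn}

The exceptional set is a fixed Boolean combination of $\alpha$-translates of finitely many sets. So having a $(P,K,\eta)$-witness is an open condition on $\alpha$. Write $\langle f,f'\rangle_{\alpha,g}=\int f\cdot(f'\circ\alpha^g)\,d\mu$.

\begin{lem}\label{lem:pair}
Let $U$ be a neighborhood of an action $\alpha$ of $G$. Let $P,K,\eta$ be as above, and let $\cF\subset\cB$ be a finite set of simple functions of mean zero. There are an action $\alpha'\in U$ with a $(P,K,\eta)$-witness and a function $\psi:G\to[0,1]$ vanishing at infinity such that
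$$\big|\langle f,f'\rangle_{\alpha',g}-\psi(g)\langle f,f'\rangle_{\alpha,g}\big|\le\eta\qquad(g\in G,\ f,f'\in\cF).$$
\end{lem}

\begin{proof}
Fix $0<p<1$ and positive integers $N,q$. Delete each edge $\{h,sh\}$ of the standard Cayley tree of $\F_2$ independently with probability $p$. For each component $C$ of what remains, do the following independently.

Divide $\Z$ into intervals of length $2qN$, with a uniformly random offset. Divide each interval into $2q$ segments of length $N$. Pair up the segments of each interval by a uniformly random perfect matching, and mark one segment of each pair by a fair coin. For each pair $J,J+j$, with $J$ marked, choose an independent point $y\in X$ with law $\mu$. For $h\in C$ and $m\in J$ set
$$\xi_{(h,m)}=\xi_{(h,m+j)}=\alpha^{(h,m)}y,\qquad t_{(h,m)}=j,\qquad t_{(h,m+j)}=-j.$$
Call the sets $C\times J$ and $C\times(J+j)$ {\em paired cells}.

The joint law of $\xi$, $t$ and the marks is invariant under right translation. This gives an action $\alpha'$ on the non-atomic space $X'$ of such configurations, with $(\alpha'^g\xi)_h=\xi_{hg}$. The elements $e$ and $g=(h,m)$ lie in the same cell with probability
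$$\psi(g)=(1-p)^{|h|}\max(0,1-|m|/N),$$
and in that case $\xi_g=\alpha^g\xi_e$. They lie in paired cells with probability at most $1/(2q-1)$. In all other cases $\xi_e$ and $\xi_g$ are independent, given the cells and the pairing. So $\E f(\xi_e)f'(\xi_g)$ is within $1/(2q-1)$ of $\psi(g)\langle f,f'\rangle_{\alpha,g}$. Take $q$ so large that this is at most $\eta$.

Let $Q$ be a finite partition refining $P$ that makes measurable the functions in $\cF$, the finitely many sets defining a basic neighborhood inside $U$, and the relevant $\alpha$-translates of those sets. Identify $X'$ with $X$ by an isomorphism that takes $\{\xi_e\in D\}$ to $D$ for each atom $D$ of $Q$. This gives the required inequality.

If $p$ is small and $N$ is large, then $\psi$ is close to $1$ on any prescribed finite set. It follows that $\alpha'\in U$. Take the function $t_e$, and let $A$ be the event that the cell of $e$ is marked. The first two conditions for a witness hold almost surely. The third holds whenever $K$ lies in the cell of $e$, which has probability greater than $1-\eta$ for such $p$ and $N$.
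\end{proof}

\begin{proof}[Proof of theorem \ref{thm:cartan}]
Choose refining finite partitions $P_k$ that generate the $\sigma$-algebra and finite sets $K_k$ increasing to $G$. Choose $\cF_k$ as in \S\ref{sec:limit}, consisting of simple functions. Starting from any action, apply lemma \ref{lem:pair} repeatedly with the data $P_k,K_k,2^{-k},\cF_k$. This gives actions $\alpha_k$ and functions $\psi_k$.

At each step choose the next neighborhood $U_k$ of $\alpha_k$ so that its closure lies in $U_{k-1}$, its diameter in a complete metric is at most $2^{-k}$, and all its members have a $(P_k,K_k,2^{-k})$-witness. Then $\alpha_k$ converges to an action $\beta$ that has such a witness $(t_k,A_k)$ for every $k$.

For $f,f'\in\cF_j$, the inequalities of the lemma add up to
$$|\langle f,f'\rangle_{\beta,g}|\le\psi_j(g)+2^{1-j}\qquad(g\in G).$$
So $\beta$ is mixing. As $G$ is torsion-free, each nontrivial element acts ergodically, and therefore $\beta$ is free.

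Put $T_kx=\beta^{z^{t_k(x)}}x$ when $t_k$ takes the value $-t_k(x)$ at that point, and $T_kx=x$ otherwise. This is an orbit-preserving involution. Since $z$ is central, the witness conditions show that $T_k$ and $A_k$ satisfy the Jones--Schmidt criterion. Thus $R\cong R\times R_0$.

Consequently $M=L^\infty(X)\rtimes G$ is isomorphic to $M\bar\otimes N$, where $N=\bigotimes_{k\ge1}M_2(\mathbb C)$ is the hyperfinite II$_1$ factor. Let $v_k$ and $w_k$ be the matrices $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in the $k$-th tensor factor. The algebras
$$\mathcal A_1=L^\infty(X)\bar\otimes\{v_k:k\ge1\}'',\qquad\mathcal A_2=L^\infty(X)\bar\otimes\{w_k:k\ge1\}''$$
are Cartan subalgebras of $M\bar\otimes N$. The unitaries $1\otimes v_k$ lie in $\mathcal A_1$, are orthogonal to $\mathcal A_2$, and form a central sequence. If a unitary $u$ conjugated $\mathcal A_1$ onto $\mathcal A_2$, then $\|u(1\otimes v_k)u^*-1\otimes v_k\|_2$ would equal $\sqrt2$ for all $k$ and would also tend to $0$. So no such unitary exists.
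\end{proof}

\begin{thebibliography}{MRV13}
\bibitem[AW13]{AW13} M. Ab\'ert and B. Weiss, Bernoulli actions are weakly contained in any free action, Ergodic Theory Dynam. Systems 33 (2013).
\bibitem[Bo11]{Bo11} L. Bowen, Orbit equivalence, coinduced actions and free products, Groups Geom. Dyn. 5 (2011); arXiv:0906.4573.
\bibitem[Bo15]{Bo15} L. Bowen, Weak density of orbit equivalence classes of free group actions, Groups Geom. Dyn. 9 (2015).
\bibitem[Dy59]{Dy59} H. Dye, On groups of measure preserving transformations I, Amer. J. Math. 81 (1959).
\bibitem[ET10]{ET10} I. Epstein and T. Tsankov, Modular actions and amenable representations, Trans. Amer. Math. Soc. 362 (2010).
\bibitem[Ga00]{Ga00} D. Gaboriau, Co\^ut des relations d'\'equivalence et des groupes, Invent. Math. 139 (2000).
\bibitem[GL09]{GL09} D. Gaboriau and R. Lyons, A measurable-group-theoretic solution to von Neumann's problem, Invent. Math. 177 (2009).
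\bibitem[GP05]{GP05} D. Gaboriau and S. Popa, An uncountable family of nonorbit equivalent actions of $\F_n$, J. Amer. Math. Soc. 18 (2005).
\bibitem[Ha79]{Ha79} U. Haagerup, An example of a nonnuclear C$^*$-algebra, which has the metric approximation property, Invent. Math. 50 (1979).
\bibitem[Hj06]{Hj06} G. Hjorth, A lemma for cost attained, Ann. Pure Appl. Logic 143 (2006).
\bibitem[Hj09]{Hj09} G. Hjorth, Mixing actions of groups with the Haagerup approximation property, Fund. Math. 203 (2009).
\bibitem[Io11]{Io11} A. Ioana, Cocycle superrigidity for profinite actions of property (T) groups, Duke Math. J. 157 (2011).
\bibitem[JS87]{JS87} V. Jones and K. Schmidt, Asymptotically invariant sequences and approximate finiteness, Amer. J. Math. 109 (1987).
\bibitem[Ki15]{Ki15} Y. Kida, Stable actions of central extensions and relative property (T), Israel J. Math. 207 (2015).
\bibitem[MRV13]{MRV13} N. Meesschaert, S. Raum and S. Vaes, Stable orbit equivalence of Bernoulli actions of free groups and isomorphism of some of their factor actions, Expo. Math. 31 (2013).
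\bibitem[MT18]{MT18} B. Miller and A. Tserunyan, Edge sliding and ergodic hyperfinite decomposition, arXiv:1704.06019.
\bibitem[Or72]{Or72} D. Ornstein, On the root problem in ergodic theory, Proc. Sixth Berkeley Symp. Math. Statist. Probab., vol. II (1972).
\bibitem[OW80]{OW80} D. Ornstein and B. Weiss, Ergodic theory of amenable group actions I: the Rohlin lemma, Bull. Amer. Math. Soc. 2 (1980).
\bibitem[Po13]{Po13} S. Popa, Some open problems in W$^*$-rigidity, lecture slides, Paris, June 2013.
\bibitem[PV10]{PV10} S. Popa and S. Vaes, Actions of $\F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group, J. Amer. Math. Soc. 23 (2010).
\bibitem[TD15]{TD15} R. Tucker-Drob, Weak equivalence and non-classifiability of measure preserving actions, Ergodic Theory Dynam. Systems 35 (2015).
\bibitem[Wr26]{Wr26} K. Wr\'obel, Orbit equivalence and total weak mixing of free group actions, arXiv:2608.20165.
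\end{thebibliography}

\end{document}
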